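\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\begin{flushleft}
{\Large\bf The Hodge conjecture for the powers of a very general abelian cover of a curve}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

{\bf Abstract.} We consider a curve with an action of a finite abelian group, very general among the curves of its topological type. We prove the Hodge conjecture for all powers of the curve and of its Jacobian. The group, the genus of the quotient and the ramification are arbitrary. As an application we obtain the Hodge conjecture for a very general intersection of two diagonal hypersurfaces of the same degree, and the Tate conjecture for most such intersections over $\Q$.

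\section{Introduction and Main results}

The hypergeometric integrals
\begin{equation}
\int_\gamma\prod_{1\le j\le n}(x-z_j)^{\lambda_j}\,dx\qquad(\lambda_j\in\Q)
\end{equation}
are periods of abelian covers of the projective line. A determinant of such integrals is, up to an elementary factor, a product of values of the gamma function. Relations among these products correspond to Hodge classes on powers of the cover. Such classes occur in arbitrarily large codimension, even for very general $z_j$, and they need not be polynomials in divisor classes.

Their algebraicity is known in several cases. Three branch points lead to Fermat curves, which were studied by Shioda \cite{Sh} and are now covered by the Hodge conjecture for abelian varieties of CM type \cite{O1}. General Prym varieties of double covers are treated in \cite{BP}. Schoen \cite{Sc} constructed cycles for the Weil classes of cyclic covers under a condition on the branching, and Patel and Zhang \cite{PZ} did so for unramified abelian covers. The recent results on Weil classes of general abelian varieties \cite{Ma}\cite{O2} concern dimension at most eight. In this article we treat all Hodge classes on all powers of a very general abelian cover.

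\medskip
Let $\Sigma$ be a closed oriented surface of genus $g$, and $S\subset\Sigma$ a finite set with $2g-2+|S|>0$. Fix a surjection
$$\theta:\ H=H_1(\Sigma\setminus S,\Z)\longrightarrow G$$
onto a finite abelian group; it may be trivial around some points of $S$. Each point of the Teichm\"uller space of $(\Sigma,S)$ gives a curve $X$ and a branched $G$-cover $\pi:C\to X$. We say that $C$ is {\it of type $\theta$}. Every curve with a faithful action of a finite abelian group arises in this way. The words {\it very general} exclude a countable union of proper closed analytic subsets.

Consider the orientation preserving homeomorphisms of $\Sigma$ which fix $S$ pointwise and preserve $\theta$. Let $\Gamma$ be the group of their lifts to $C$, and let $\g$ be the Lie algebra of the Zariski closure of the image of $\Gamma$ in $GL(H^1(C,\C))$. Up to finite index, this image is the monodromy group of an algebraic family of curves of type $\theta$. Hence $\g$ is semisimple \cite[4.2.9]{D1}. For an abelian variety $B$, we let $\g$ act on $H^*(C^k\times B,\C)$ through the factors $C$.

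\begin{thm}
Let $k\ge1$, and let $B$ be an abelian variety of CM type, possibly a point.

{\rm(1)} For every curve $C$ of type $\theta$, each Hodge class on $C^k\times B$ which is annihilated by $\g$ is algebraic.

{\rm(2)} For a very general curve $C$ of type $\theta$, the Hodge conjecture holds for $C^k\times B$ and for $J(C)^k\times B$.
\end{thm}

For $d\ge2$, $1\le m\le n-2$ and distinct complex numbers $z_1,\dots,z_n$, let $X_m(z)\subset\PP^{n-1}$ be the smooth $m$-dimensional complete intersection
\begin{equation}
\sum_{1\le j\le n}z_j^{\,i}\,x_j^{\,d}=0\qquad(0\le i\le n-m-2).
\end{equation}
Every smooth complete intersection of two diagonal hypersurfaces of degree $d$ in $\PP^{n-1}$, $n\ge4$, is isomorphic to some $X_{n-3}(z)$.

\begin{thm}
Fix $d$ and $n$, and let $Y(z)$ run over all finite products of the varieties $X_m(z)$.

{\rm(1)} For very general $z\in\C^n$, the Hodge conjecture holds for every $Y(z)$.

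{\rm(2)} Let $\ell$ be a prime. For $z\in\Q^n$ outside a thin set, the Hodge conjecture and the $\ell$-adic Tate conjecture hold for every $Y(z)$.
\end{thm}

We show that every class annihilated by $\g$ comes, by an algebraic correspondence, from an abelian variety of CM type. The theorem of \cite{O1} enters only after this. The determinant cycle in Section 4 is essentially Schoen's, and the cohomological argument behind it is Deligne's computation of the determinant of cohomology by symmetric powers of a curve. The algebra $\g$ has been determined in many cases \cite{DM}\cite{R}\cite{MN}\cite{L}\cite{LLS}. We give a proof for all $\theta$, because we need the complete list of isomorphisms between its eigenspace representations. We do not treat the additional Hodge classes which appear on special curves of type $\theta$.

\section{Proof of Theorem 1}

Cohomology has complex coefficients unless we say otherwise. For a smooth projective variety $Y$, let $T(Y)\subset H^*(Y)$ be the sum of the images of all algebraic correspondences $H^*(B)\to H^*(Y)$, where $B$ runs over the abelian varieties of CM type. This subspace is defined over $\Q$, and it contains the algebraic classes.

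\begin{lem}
{\rm(1)} The spaces $T(Y)$ are stable under exterior products, and under algebraic correspondences with complex coefficients.

{\rm(2)} If $\Phi$ is a Fermat variety, then $T(\Phi)=H^*(\Phi)$.

{\rm(3)} Every Hodge class in $T(Y)$ is algebraic.
\end{lem}

\noindent{\bf Proof.}
(1) Algebraic correspondences can be composed, and a product of abelian varieties of CM type is of CM type.

(2) Write $\Phi^s$ for the Fermat variety of dimension $s$ and of a fixed degree. The Jacobian of $\Phi^1$ is of CM type \cite{Sh}. For $s\ge2$, the blow-up of $\Phi^{s-1}\times\Phi^1$ along $\Phi^{s-2}\times\Phi^0$ has a surjective morphism to $\Phi^s$ \cite{SK}. Push-forward by a surjective morphism is surjective on cohomology. So the claim follows by induction from (1) and the blow-up formula.

(3) Finitely many correspondences give a surjection of polarizable rational Hodge structures, from a sum of Tate twists of groups $H^i(B,\Q)$ onto the rational form of $T(Y)\cap H^{2p}(Y)$. This surjection splits, so a Hodge class lifts to a sum of Hodge classes on the varieties $B$. By \cite{O1}, every rational Hodge class on a complex abelian variety of CM type is a rational combination of classes of algebraic cycles.
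\hfill$\square$

\medskip
We regard a character $\chi$ of $G$ as a character of $H$. Let $S_\chi\subset S$ be the set of points around which $\chi$ is nontrivial. Let $L_\chi$ be the local system on $\Sigma\setminus S_\chi$ with monodromy $\chi$. The decomposition into $G$-eigenspaces is
\begin{equation}
H^1(C)=\bigoplus_\chi V_\chi,\qquad V_\chi=H^1(\Sigma\setminus S_\chi,L_\chi).
\end{equation}
We have $\dim V_1=2g$, and $\dim V_\chi=2g-2+|S_\chi|$ for $\chi\ne1$. Each $V_\chi$ is stable under $\Gamma$, and the intersection form identifies $V_{\bar\chi}$ with the dual of $V_\chi$.

\medskip
We begin with the sphere. Let $Q\subset S^2$ be finite, and let $\Pi$ be the pure mapping class group of $(S^2,Q)$. Let $\alpha=(\alpha_p)_{p\in Q}$ be a tuple of roots of unity with product $1$, whose support $\{p\mid\alpha_p\ne1\}$ has $N\ge3$ points. Let $W(\alpha)$ be the first cohomology of the corresponding local system on the complement of the support. It has dimension $N-2$, and $\Pi$ acts on it projectively, preserving a nondegenerate Hermitian form.

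We recall the following description of the action, for $N\ge4$ \cite[\S\S2, 9, 12]{DM}. An arc $e$ between two points of the support defines a vector $v_e\neq0$. The vectors of a chain of $N-2$ consecutive arcs form a basis, and consecutive vectors are not orthogonal. Normalize the Dehn twist about the boundary of a disc so that it is the identity on the local system outside the disc. Then, with a suitable orientation convention:

\begin{itemize}
\item[(a)] The twist around an arc $e$ from $p_i$ to $p_j$ is a pseudo-reflection $R_e$, that is, $R_e-1$ has rank one. The image of $R_e-1$ is $\C v_e$, its kernel is $v_e^\perp$, and $\det R_e=\alpha_i\alpha_j$.
\item[(b)] The twist around three points $p_1,p_2,p_3$ of the support is the product $R_{12}R_{13}R_{23}$ for suitable arcs. Its eigenvalues are $\alpha_1\alpha_2\alpha_3$, twice, and $1$, with multiplicity $N-4$.
\item[(c)] The twist around an arc with an end outside the support acts trivially.
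\end{itemize}

Suppose $N=4$. A double transposition of the support is realized by a M\"obius transformation. This transformation preserves the isotopy class of every essential simple closed curve in the four-punctured sphere, so it commutes with all Dehn twists. Hence it gives a projective equivalence between $W(\alpha)$ and the representation of the permuted tuple. Moreover $W(\bar\alpha)=W(\alpha)^\vee$ is projectively equivalent to $W(\alpha)$, because the dimension is two. We denote by $E$ the group generated by the double transpositions and by $\alpha\mapsto\bar\alpha$.

Given two tuples $\alpha,\alpha'$, let $\h\subset\mathfrak{sl}(W(\alpha))\oplus\mathfrak{sl}(W(\alpha'))$ be the Lie algebra of the Zariski closure of the projective image of $\Pi$. It is a quotient of the algebra $\g$ of a cover of the sphere, and so it is semisimple.

\begin{lem}
The space $W(\alpha)$ is irreducible under $\Pi$. If $\h$ acts on it nontrivially, then the following hold.

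{\rm(1)} If $W(\alpha)\cong W(\alpha')$ as $\h$-modules, then either $\alpha'=\alpha$, or $N=4$ and $\alpha'\in E\alpha$.

{\rm(2)} The image of $\h$ is $\mathfrak{sp}(W(\alpha))$ if $\alpha=\bar\alpha$, and $\mathfrak{sl}(W(\alpha))$ otherwise.
\end{lem}

\noindent{\bf Proof.}
Put $W=W(\alpha)$; we may assume $N\ge4$. A nonzero invariant subspace is not orthogonal to all the vectors $v_e$ of a chain. By (a) it contains one of them, then its neighbours, and finally all of them. So $W$ is irreducible under the $R_e$.

If $\h$ acts nontrivially, there is an irreducible $\h$-submodule $U\subset W$ of dimension at least two. Each $R_e$ normalizes the image of $\h$ and fixes a nonzero vector of $U$. Thus $R_eU$ is an irreducible submodule which meets $U$, and $R_eU=U$. Therefore $U=W$, and $W$ is irreducible under $\h$.

(1) Let $f:W\to W(\alpha')$ be an isomorphism of $\h$-modules. Since $\Pi$ normalizes $\h$, Schur's lemma shows that $f$ intertwines the projective actions of $\Pi$. By (a) and (c), the tuples $\alpha$ and $\alpha'$ have the same support. For each arc $e$ we have
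$$fR_ef^{-1}=c_eR'_e,\qquad c_e\in\C^*.$$

Suppose $N\ge5$. The fixed hyperplanes of $fR_ef^{-1}$ and $R_e'$ have a nonzero intersection, so $c_e=1$. Taking determinants in (a) and traces in (b), we obtain
$$\alpha_i\alpha_j=\alpha'_i\alpha'_j,\qquad
\alpha_i\alpha_j\alpha_k=\alpha'_i\alpha'_j\alpha'_k$$
for distinct points of the support. Hence $\alpha'=\alpha$.

Suppose $N=4$. The ratio of the two eigenvalues gives $\alpha'_i\alpha'_j=(\alpha_i\alpha_j)^{\pm1}$. The group $E$ realizes all eight ways of inverting the three products $\alpha'_1\alpha'_2$, $\alpha'_1\alpha'_3$, $\alpha'_2\alpha'_3$. Replacing $\alpha'$ by an element of $E\alpha'$, we may therefore assume that $\alpha'_i\alpha'_j=\alpha_i\alpha_j$ for these three pairs. Then $\alpha'=\alpha$ or $\alpha'=-\alpha$ on the support.

In the second case, (b) gives $c_{12}c_{13}c_{23}=-1$. On the other hand, the equality of spectra $\{1,\alpha_i\alpha_j\}=c_{ij}\{1,\alpha_i\alpha_j\}$ forces $c_{ij}=1$ unless $\alpha_i\alpha_j=-1$. After renumbering we thus have $\alpha_1\alpha_2=\alpha_3\alpha_4=-1$, and
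$$-\alpha=(\bar\alpha_2,\bar\alpha_1,\bar\alpha_4,\bar\alpha_3)\in E\alpha .$$

(2) We use \cite[Theorem 1.5]{K} (see also \cite{BH}): a semisimple Lie algebra which acts irreducibly on $W$ and is normalized by a pseudo-reflection is $\mathfrak{sl}(W)$, $\mathfrak{so}(W)$ or $\mathfrak{sp}(W)$. For $N=4$ there is nothing more to prove. For $N\ge5$, the last two possibilities imply $W(\alpha)\cong W(\bar\alpha)$, and so $\alpha=\bar\alpha$ by (1). Conversely, if $\alpha=\bar\alpha$, the intersection form is an invariant symplectic form on $W$, which excludes the other two algebras.
\hfill$\square$

\medskip
We now return to an arbitrary genus.

\begin{prop}
Let $V_\chi\ne0$.

{\rm(1)} If $\g$ acts trivially on $V_\chi$, then $g=0$. Otherwise its image is $\mathfrak{sp}(V_\chi)$ if $\chi^2=1$, and $\mathfrak{sl}(V_\chi)$ if $\chi^2\neq1$.

{\rm(2)} Suppose that $\g$ acts nontrivially on $V_\chi$ and that $V_\chi\cong V_{\chi'}$ as $\g$-modules. If $\dim V_\chi\ge3$, then $\chi'=\chi$. If $\dim V_\chi=2$, then either $\chi'=\chi^{\pm1}$, or $g=0$ and the tuples of local monodromies of $\chi$ and $\chi'$ lie in the same $E$-orbit.
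\end{prop}

\noindent{\bf Proof.}
For $g=0$ this is Lemma 2. Let $g\ge1$. For $\chi=1$, assertion (1) holds because $\Gamma$ maps onto a subgroup of finite index in $Sp_{2g}(\Z)$.

\medskip
{\it Step 1: choice of curves.} Let $P\subset H$ be generated by the loops around the points of $S$. Suppose that the images of $h_1,\dots,h_s\in H$ form a basis of an isotropic direct summand of $H/P=H_1(\Sigma,\Z)$. Then the $h_i$ are represented by disjoint simple closed curves in $\Sigma\setminus S$ with connected complement. Indeed, this holds modulo $P$ by \cite[Chapter 6]{FM}. Pushing a point of $S$ along a loop $\gamma$ changes each class $h$ by $\pm\langle h,\gamma\rangle$ times the loop around that point, so the components in $P$ can be adjusted at will.

Let $\chi\ne1$, and choose a splitting $H=\Z^{2g}\oplus P$. The restriction of $\chi$ to $\Z^{2g}$ has cyclic image. Hence there is a symplectic basis $a_1,b_1,\dots,a_g,b_g$ such that
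\begin{equation}
\chi(a_i)=1\quad(1\le i\le g),\qquad \chi(b_i)=1\quad(2\le i\le g).
\end{equation}

\medskip
{\it Step 2: isomorphic eigenspaces have characters with the same kernel.} Let $c\subset\Sigma\setminus S$ be a nonseparating simple closed curve. A power of the Dehn twist about $c$ lifts to the product of the twists about the components $\tilde c$ of $\pi^{-1}(c)$. The logarithm of this lift is
$$\nu_c:\ x\longmapsto\pm\sum_{\tilde c}\langle x,\tilde c\rangle\,\tilde c .$$
It belongs to $\g$, and its image is the span of the classes $\tilde c$. This span is a quotient of the permutation module of $G/\langle\theta(c)\rangle$. The relations are the boundaries of the components of $C\setminus\pi^{-1}(c)$, which are indexed by $G/\theta(c^\perp)$, where $c^\perp=\{h\in H\mid\langle h,c\rangle=0\}$. Therefore
\begin{equation}
\begin{aligned}
\nu_c|_{V_\chi}&=0&&\text{if }\chi(c)\ne1,\\
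\nu_c|_{V_\chi}&\ne0&&\text{if }\chi(c)=1\text{ and }\chi(c^\perp)\ne\{1\}.
\end{aligned}
\end{equation}
Also $\nu_c|_{V_1}\ne0$ for every such $c$. Since these curves generate $H$, it follows that $V_1\not\cong V_\chi$ for $\chi\ne1$.

Now let $\chi,\chi'\ne1$ and $V_\chi\cong V_{\chi'}\neq0$. With the basis (2.2), the group $\ker\chi\subset H$ is generated by the classes $c=a_g+h$, where $h\in\ker\chi$ has $a_g$-coordinate zero. By Step 1 each of them is represented by a nonseparating simple closed curve.

We check that $\chi(c^\perp)\ne\{1\}$. If $S_\chi\ne\emptyset$, this is clear from $P\subset c^\perp$. If $S_\chi=\emptyset$, then $g\ge2$ and $\chi(b_1)\ne1$. Since $\langle b_g,c\rangle=\pm1$, some class $b_1+sb_g$ lies in $c^\perp$, and $\chi$ is nontrivial on it.

By (2.3), $\nu_c$ is nonzero on $V_\chi$, hence on $V_{\chi'}$, and so $\chi'(c)=1$. By symmetry $\ker\chi=\ker\chi'$. Thus $\chi'=\chi^a$ with $a$ prime to the order $d$ of $\chi$.

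\medskip
{\it Step 3: reduction to the sphere.} Let $\chi\neq1$, and let $\omega$ be a primitive $d$-th root of unity. If $g=1$, $|S_\chi|=2$ and the local monodromies $\beta^{\pm1}$ of $\chi$ have order $d$, we take $\omega=\beta$. Choose $h\in\Z b_1\oplus P$ with $\chi(h)=\omega$. By Step 1, the classes
$$c_1=a_1+h,\qquad c_i=a_i+c_1\quad(2\le i\le g)$$
are represented by disjoint curves which cut $\Sigma$ into a sphere with $2g$ holes. We have $\chi(c_i)=\omega\ne1$, so $L_\chi$ has no cohomology on the circles $c_i$. The Mayer--Vietoris sequence then gives
\begin{equation}
V_\chi\cong W(\alpha),\qquad
\alpha=\bigl(\omega,\omega^{-1},\dots,\omega,\omega^{-1};\ \text{local monodromies of }\chi\bigr).
\end{equation}
The same curves give $V_{\chi^a}\cong W(\alpha^a)$ for $a$ prime to $d$.

The mapping class group of the cut surface maps onto the group $\Pi$ of the sphere obtained by collapsing the holes to marked points. A subgroup of finite index preserves $\theta$, and (2.4) is projectively equivariant for this subgroup. Hence the image of $\g$ in $\mathfrak{sl}(V_\chi)\oplus\mathfrak{sl}(V_{\chi^a})$ contains the algebra $\h$ of the pair $(\alpha,\alpha^a)$.

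The support of $\alpha$ has at least four points. By (a), an arc between its first two points gives a pseudo-reflection of determinant $1$, which is a nontrivial unipotent element. So $\h$ acts nontrivially, and Lemma 2 applies. If $d>2$, it shows that the image of $\g$ is $\mathfrak{sl}(V_\chi)$. If $d=2$, the image contains $\mathfrak{sp}(V_\chi)$ and preserves the intersection form. This proves (1).

Suppose finally that $V_\chi\cong V_{\chi^a}$. If the dimension is at least three, Lemma 2 gives $\omega^a=\omega$. If it is two, then $\alpha=(\omega,\omega^{-1},\beta,\beta^{-1})$, where $\beta=\omega$ in case $g=2$. Lemma 2 shows that $\omega^a$ is one of these four entries. Since $\omega^a$ has order $d$, our choice of $\omega$ gives $\omega^a=\omega^{\pm1}$. Together with Step 2, this proves (2).
\hfill$\square$

\begin{prop}
For every curve $C$ of type $\theta$ and every $k\ge1$,
$$H^*(C^k)^{\g}\subset T(C^k).$$
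\end{prop}

\noindent{\bf Proof.}
The K\"unneth projectors of a curve, the projectors onto the $V_\chi$ and the permutations of the factors are algebraic correspondences with complex coefficients. By Lemma 1(1), it suffices to treat the invariants in a product $V_{\chi_1}\otimes\dots\otimes V_{\chi_s}$.

By Proposition 1(1), each nontrivial module $V_\chi$ is the standard representation of one simple ideal of $\g$, of type $\mathfrak{sl}$ or $\mathfrak{sp}$, and the other ideals act trivially on it. If $V_\chi$ and $V_{\chi'}$ belong to the same ideal, then $V_{\chi'}$ is isomorphic to $V_\chi$ or to $V_{\bar\chi}$. Now use Proposition 1(2) and the first fundamental theorem of invariant theory \cite{W}. Up to permutation, the invariants are spanned by products of tensors of three kinds:

\begin{itemize}
\item[(i)] vectors in a space $V_\chi$ on which $\g$ acts trivially;
\item[(ii)] elements of $\bigwedge^rV_\chi\subset V_\chi^{\otimes r}$, where $\chi\ne1$ and $r=\dim V_\chi$;
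\item[(iii)] invariants in $V_\chi\otimes V_{\chi'}$, where both factors belong to the same simple ideal.
\end{itemize}

In case (i) we have $g=0$. The algebra $\g$ is defined over $\Q$, so it also acts trivially on $V_\psi$ for every Galois conjugate $\psi$ of $\chi$. Thus $\Gamma$ acts on $V_\psi$ through a finite group, and irreducibly by Lemma 2. By Schur's lemma, the invariant Hermitian form $\sqrt{-1}\int_Cx\wedge\bar y$ is definite on $V_\psi$. Hence each $V_\psi$ is purely of type $(1,0)$ or purely of type $(0,1)$. The rational Hodge structure underlying $\bigoplus_\psi V_\psi$ therefore has a commutative Mumford--Tate group. It is the $H^1$ of a quotient of $J(C)$ of CM type, and so $V_\chi\subset T(C)$.

Case (ii) is Lemma 3, which is proved in Section 4.

In case (iii) the invariants form at most a line. If $\chi'=\bar\chi$, this line is spanned by a component of the class of the diagonal. If $\chi'=\chi\ne\bar\chi$, there is an invariant only when $r=2$, and it is of kind (ii). In the remaining case, Proposition 1(2) shows that $g=0$, that $r=2$, and that the tuple of $\chi'$ arises from the tuple of $\chi$ or $\bar\chi$ by a double transposition. The M\"obius transformation which realizes this permutation lifts to an isomorphism between $C/\ker\chi'$ and $C/\ker\chi$. It gives an algebraic correspondence which maps $V_\chi$ or $V_{\bar\chi}$ isomorphically onto $V_{\chi'}$. This map commutes with $\Gamma$ up to scalars, hence with $\g$. It therefore carries an invariant of one of the two preceding forms to the given one.
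\hfill$\square$

\medskip
Proposition 2 gives
$$H^*(C^k\times B)^{\g}=H^*(C^k)^{\g}\otimes H^*(B)\subset T(C^k\times B),$$
and Theorem 1(1) follows from Lemma 1(3).

The locus where a given rational class is a Hodge class is a closed analytic subset of the Teichm\"uller space, and there are countably many classes to consider. So a Hodge class on $C^k\times B$, for very general $C$, is a Hodge class at every point. Its $\Gamma$-translates are then Hodge classes in a fixed lattice, with the same norm for a polarization. They are finite in number, so $\g$ annihilates the class, and it is algebraic by (1).

Finally, let $g_C$ be the genus of $C$. The sum map $C^{g_C}\to J(C)$ is surjective and generically finite. A Hodge class on $J(C)^k\times B$ is thus a multiple of the push-forward of its pull-back to $C^{kg_C}\times B$, and so it is algebraic. Theorem 1 is proved.

\section{Proof of Theorem 2}

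We use a parametrization due to Terasoma \cite{T}. Put $F(t)=\prod_j(t-z_j)$. The solutions of the linear system $\sum_jz_j^{\,i}y_j=0$ $(0\le i\le n-m-2)$ are
$$y_j=\frac{f(z_j)}{F'(z_j)},\qquad f\in\C[t],\quad\deg f\le m .$$
In particular $C=X_1(z)$ is a $(\Z/d)^{n-1}$-cover of $\PP^1$, branched at $z_1,\dots,z_n$. Choose $c_j$ with $c_j^{\,d}=F'(z_j)^{m-1}$. Multiplication of polynomials gives the map
\begin{equation}
C^m\longrightarrow X_m(z),\qquad
(x^{(1)},\dots,x^{(m)})\longmapsto\Bigl(c_j\prod_{1\le l\le m}x_j^{(l)}\Bigr)_{1\le j\le n}.
\end{equation}
A point of $C$ has at most one vanishing coordinate, and $m<n$, so (3.1) is a morphism. It lies over the finite map $(\PP^1)^m\to\PP^m$, and hence it is finite and surjective. By pull-back and push-forward, both conjectures for $Y(z)$ follow from the same conjectures for the powers of $C$. Thus (1) follows from Theorem 1(2).

For (2), we may assume that $C$ has positive genus. The curves $X_1(z)$ form a family over the configuration space of $n$ points of the affine line, defined over $\Q$. The Zariski closure of its geometric monodromy group has Lie algebra $\g$. Consider the action of the arithmetic fundamental group of the base on $H^1(C,\Z_\ell)$. By Serre's form of Hilbert's irreducibility theorem \cite[\S10.6]{Se}, the Galois group of $\Q$ has the same image for all $z\in\Q^n$ outside a thin set. Fix such a $z$.

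The action on $H^1(C,\Z_\ell)$ determines the cyclotomic character, through the Weil pairing. Hence a Tate class in $H^{2p}(C^k,\Q_\ell(p))$ is fixed by a subgroup of finite index of the geometric monodromy group, and it is annihilated by $\g$. Every Hodge class on $C^k$ is a Tate class, by Deligne's theorem that Hodge classes on abelian varieties are absolute Hodge \cite{D2}. So Theorem 1(1) gives the Hodge conjecture for $C^k$.

By Proposition 2, a Tate class on $C^k$ is a sum of images of $\ell$-adic classes on abelian varieties $B$ of CM type, under algebraic correspondences. The varieties $B$ are defined over $\overline\Q$. So are the correspondences, after we replace them by algebraically equivalent ones. The Galois action on the cohomology of $B$ is semisimple, so the given class lifts to a sum of Tate classes on the varieties $B$. By Pohlmann's theorem \cite{P}, the Tate classes on an abelian variety of CM type are spanned over $\Q_\ell$ by Hodge classes. These are algebraic by \cite{O1}. Theorem 2 is proved.

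\section{A Key Lemma}

In this section $C$ is any curve of type $\theta$. No assumption is made on the Hodge type of the determinant.

\begin{lem}
Let $\chi\ne1$ and $r=\dim V_\chi>0$. Then the line $\bigwedge^rV_\chi\subset H^r(C^r)$ is contained in $T(C^r)$.
\end{lem}

\noindent{\bf Proof.}
We prove the assertion for $\bar\chi$, which is enough. Replacing $C$ by $C/\ker\chi$, we may assume that $G$ is cyclic of order $d$ and that $\chi$ is faithful. Write
$$S_\chi=\{z_1,\dots,z_n\},\qquad D=z_1+\dots+z_n,\qquad U=X\setminus S_\chi,\qquad L=L_\chi,$$
and let $\alpha_j\ne1$ be the monodromy of $L$ around $z_j$. Then $n\ne1$ and $r=2g-2+n$. The groups $H^*_c(U,L)$ and $H^*(U,L)$ are both equal to $V_\chi$, placed in degree one.

The system $L^{\boxtimes r}$ descends to a local system $L^{(r)}$ of rank one on $\Sym^rU$. Its monodromy around the divisor $z_j+\Sym^{r-1}X$ is $\alpha_j$. The K\"unneth formula gives
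\begin{equation}
H^r_c(\Sym^rU,L^{(r)})=\textstyle\bigwedge^rV_\chi .
\end{equation}
Let $\delta$ be a generator. Consider the linear system $|K_X+D|\subset\Sym^rX$, and put
$$P^\circ=|K_X+D|\cap\Sym^rU,\qquad Y=\Sym^rU\setminus P^\circ .$$

\medskip
{\it Step 1: the restriction of $\delta$ to $P^\circ$ is nonzero.} It suffices to show that $H^r_c(Y,L^{(r)})=0$. We use the Abel--Jacobi map
$$Y\longrightarrow\Pic^rX\setminus\{K_X+D\}.$$

Suppose $n\ge2$, and let $M\ne K_X+D$ be a line bundle of degree $r$. By Serre duality $H^1(M(-D))=0$, so the evaluation map $H^0(M)\to M|_D$ is surjective. The fibre over $M$ consists of the sections which vanish at no $z_j$, up to scalars. It is therefore isomorphic to $\C^{g-1}\times(\C^*)^{n-1}$. The divisor $z_j+\Sym^{r-1}X$ cuts out in $|M|$ the hyperplane of sections vanishing at $z_j$, with multiplicity one. So $L^{(r)}$ has nontrivial monodromy along a factor $\C^*$, and its compactly supported cohomology on the fibre is zero. Hence $H^*_c(Y,L^{(r)})=0$. For $g=0$ the set $Y$ is empty.

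Suppose $n=0$. Then $g\ge2$, and $L^{(r)}$ is the pull-back of a nontrivial local system $\mathcal L$ of rank one on $\Pic^rX$. Since $H^*(\Pic^rX,\mathcal L)=0$, the group $H_c^*(\Pic^rX\setminus\{K_X\},\mathcal L)$ is concentrated in degree one. The Abel--Jacobi map is a $\PP^{g-2}$-bundle over this open set. Thus $H^*_c(Y,L^{(r)})$ is concentrated in odd degrees, whereas $r$ is even.

\medskip
{\it Step 2: a dual class comes from a Fermat variety.} The dimension of $P^\circ$ is $g+n-2$ if $n\ge2$, and $g-1$ if $n=0$. Put $s=\max(n-2,0)$. By Step 1 and Poincar\'e duality there is a class $\beta\in H^s(P^\circ,(L^{(r)})^\vee)$ with
\begin{equation}
\int_{P^\circ}\delta\cup\beta\ne0 .
\end{equation}
If $n\le2$, then $\beta$ is a constant section. In that case we let $\Phi$ be a point and put $b=1$.

Let $n\ge3$. Taking the residues of a logarithmic form at $z_1,\dots,z_n$ gives a map
$$\rho:\ P^\circ\longrightarrow A=\Bigl\{(x_1:\dots:x_n)\in\PP^{n-1}\ \Bigm|\ \sum_jx_j=0,\ \prod_jx_j\ne0\Bigr\}.$$
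It is a bundle of affine spaces of dimension $g$. Hence $(L^{(r)})^\vee|_{P^\circ}=\rho^*\mathcal K$ for a local system $\mathcal K$ on $A$, and $\beta=\rho^*\beta_0$ with $\beta_0\in H^s(A,\mathcal K)$.

The monodromy of $\mathcal K$ around $x_j=0$ is $\alpha_j^{-1}\ne1$, and these hyperplanes have normal crossings in $\{\sum_jx_j=0\}$. Therefore $H^s_c(A,\mathcal K)\to H^s(A,\mathcal K)$ is an isomorphism. Let $\Phi$ be the Fermat variety $\sum_jy_j^d=0$. The equations $x_j=y_j^d$ make the open set $\Phi^\circ=\{\prod_jy_j\ne0\}$ a finite unramified cover of $A$, on which $\mathcal K$ is trivial. The pull-back of $\beta_0$ to $\Phi^\circ$ comes from a class with compact support. So it is the restriction of a class $b\in H^s(\Phi)$.

\medskip
{\it Step 3: the correspondence.} Form the fibre product of $P^\circ$ with $(\pi^{-1}U)^r$ over $\Sym^rU$ and, if $n\ge3$, also with $\Phi^\circ$ over $A$. It is finite and surjective over $P^\circ$. Choose a component which dominates $P^\circ$, and let $Z$ be a resolution of its closure in $C^r\times\Phi$. Denote the projections by
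$$f:Z\longrightarrow C^r,\qquad h:Z\longrightarrow\Phi .$$

The connected open set $Z^\circ=f^{-1}((\pi^{-1}U)^r)$ is proper and generically finite over $P^\circ$, and $L^{(r)}$ becomes trivial on it. Regard $\delta$ as a class on $C^r$ by (4.1). Then $f^*\delta$ is the image of a compactly supported class on $Z^\circ$, which is the pull-back of $\delta|_{P^\circ}$. The restriction of $h^*b$ to $Z^\circ$ is the pull-back of $\beta$. These two identifications hold up to nonzero constants, which depend on the trivializations. By (4.2) we obtain
$$\int_{C^r}\delta\cup f_*h^*b=\int_Zf^*\delta\cup h^*b\ne0 .$$

The class $f_*h^*b$ lies in $T(C^r)$, by Lemma 1(1) and (2). The projector onto $\bigwedge^rV_{\bar\chi}$ is an algebraic correspondence with complex coefficients, and it is adjoint to the projector onto $\bigwedge^rV_\chi=\C\delta$. It therefore sends $f_*h^*b$ to a nonzero element of $\bigwedge^rV_{\bar\chi}\cap T(C^r)$, and the lemma follows.
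\hfill$\square$

\end{document}
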